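# A proof of the global Kuramoto conjecture for the infinite dimensional Kuramoto model with Gaussian frequencies

Claude

*Autonomous unpublished manuscript*

**Abstract**

The infinite dimensional Kuramoto model with Gaussian natural frequencies is studied for arbitrary coupling strength $K$ and for initial conditions subject to no smallness, smoothness or symmetry assumption. It is proved that every solution tends either to the de-synchronous state or to the circle of partially locked states found by Kuramoto. Above the transition point, the second alternative holds for an open and dense set of initial conditions. Thus Kuramoto's bifurcation diagram, previously justified near its branches, describes the dynamics globally. The main step is a Liouville theorem for solutions defined for all time. It is derived from a Szegő-type inequality comparing a Dirac system with a Schrödinger equation. This inequality is combined with the convexity of a heat trace when the mean field is small, and with Nehari's theorem when it is large. The two ranges overlap.

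**Keywords**: Kuramoto model; global stability; partially locked state; Riccati equation; trace formula; Hankel operator

## 1 Introduction

The onset of synchronization in a large population of oscillators is usually modeled by the Kuramoto system [13]

$$\frac{d\theta_j}{dt}=\omega_j+\frac KN\sum_{k=1}^N\sin(\theta_k-\theta_j),\qquad j=1,\dots,N,\tag{1.1}$$

where $K>0$ and the frequencies $\omega_j$ are drawn from a density $g$. Coherence is measured by the order parameter $N^{-1}\sum_j e^{i\theta_j}$. As $N\to\infty$, the system is replaced by the continuous model (2.1) for a distribution $\rho_t(\theta,\omega)$, with order parameter $\eta(t)$. Throughout the paper,

$$g(\omega)=e^{-\omega^2/2}/\sqrt{2\pi},\qquad K_c=\frac{2}{\pi g(0)}=2\sqrt{2/\pi}.$$

Any other Gaussian is reduced to this one by a rotating frame and a change of the time scale.

The *de-synchronous state* $\rho\equiv1/2\pi$ is stationary for every $K$. Kuramoto's equation

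$$1=K\int_{-1}^1\sqrt{1-s^2}\;g(Krs)\,ds\tag{1.2}$$

has a root $r=r_*>0$ exactly when $K>K_c$, and the root is unique. It defines the *partially locked state* $\rho_*$. In this state, an oscillator with $|\omega|\le Kr_*$ rests at $\theta=\arcsin(\omega/Kr_*)$, and the others have a density proportional to $|\omega-Kr_*\sin\theta|^{-1}$. Kuramoto's prediction for the long time behavior reads as follows (see [19]).

**Global Kuramoto conjecture.** The modulus $|\eta(t)|$ converges as $t\to\infty$. The limit is $0$ if $K\le K_c$. If $K>K_c$, it is $r_*$ apart from exceptional initial conditions.

Chiba [3] proved the corresponding local statements, for initial conditions close to the de-synchronous state and for $K$ below or slightly above $K_c$. He left the global problem open. It is solved here for the Gaussian distribution. The initial conditions belong to a metric space $\mathcal H$, defined in Sec.2. It contains every probability density $h(\theta,\omega)$, and every probability measure $h(\theta)$ independent of $\omega$ (the class used in [3]).

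**Theorem 1.1 (global convergence).** For any $K>0$ and $h\in\mathcal H$, one of the following holds as $t\to\infty$.

(i) $\eta(t)\to0$, and $\rho_tg$ converges weakly to $g/2\pi$.

(ii) $K>K_c$, $|\eta(t)|\to r_*$, and $\rho_t(\theta+\arg\eta(t),\omega)g$ converges weakly to $\rho_*g$.

If $h$ is independent of $\omega$ and (ii) holds, then $\eta(t)$ itself converges, at an exponential rate.

**Theorem 1.2 (generic synchronization).** Suppose that $K>K_c$. The initial conditions for which (ii) holds form an open and dense subset of $\mathcal H$. The same is true within the class of densities, and within the class of $\omega$-independent measures.

Both theorems rest on a classification of *entire solutions*. These are the mean fields $u=K\eta/2$, defined for all $t\in\mathbf R$, that solve the limiting equation (2.8).

**Theorem 1.3 (Liouville theorem).** If $K\le K_c$, the only entire solution is $u\equiv0$. If $K>K_c$, an entire solution is $0$, or is a constant of modulus $Kr_*/2$, or satisfies $u(-\infty)=0$ and $|u(t)|\to Kr_*/2$ as $t\to+\infty$. In particular, there is no nonconstant periodic, recurrent or homoclinic entire solution.

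Some comments on these statements follow.

- Alternative (i) does occur for $K>K_c$. For example, $\eta\equiv0$ if $h$ is $\pi$-periodic in $\theta$.
- Some restriction such as $h\in\mathcal H$ is necessary. There are singular stationary states in which locked oscillators sit at their unstable equilibria [8].
- The Gaussian form of $g$ is used in an essential way. The conjecture for a general even and unimodal $g$ is not proved here.
- Two numerical inequalities enter the proof, in Lemmas 3.2 and 5.4. Both can be checked by hand.

Let us recall what was known. The linear theory is due to Strogatz and Mirollo [20] for the de-synchronous state, and to Mirollo and Strogatz [14] for $\rho_*$. After [3], nonlinear damping near the de-synchronous state was proved for general $g$ by Fernandez, Gérard-Varet and Giacomin [10] and by Dietert [6]. Local asymptotic stability of $\rho_*$ was proved by Dietert, Fernandez and Gérard-Varet [9], and by Dietert [7] in Sobolev regularity.

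Fewer results are global. For the Gaussian, Dietert [6] proved $\int_0^\infty|\eta|^2dt<\infty$ for large $L^2$ data when $K<K_c$, so the subcritical part of Thm.1.1 is essentially his. Morales and Poyato [15] proved convergence to the fully locked state when $g$ has compact support and $K$ is large relative to that support and to the initial coherence. For the Lorentzian distribution, the reduction of Ott and Antonsen [17] leads to a single ordinary differential equation; see [8] for its validity. For the Gaussian there is no such closed equation. To our knowledge, no published result excludes even a time-periodic solution at a general $K>K_c$.

The idea of the proof is as follows. As in [17, 8], the long time dynamics is governed by a Riccati equation, whose solution $z$ is holomorphic in the frequency. This $z$ is the Schur function of a Dirac (Krein) system with potential $u$; see [5]. The classical trace formulae for that system and for the Schrödinger equation [5, 21] give a sharp upper bound for $z^2$ in terms of $|u|^2$ alone. Since the phase of $u$ does not appear in the bound, no symmetry of the solution is needed. An expansion in squared solutions, of the type introduced by Borg [1], transfers the bound to the Gaussian average. If $\sup|u|^2\le21/20$, we obtain a dissipation inequality. If $\sup|u|^2\ge21/20$, we obtain a maximum principle for $|u|$.

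The continuous model and its entire solutions are introduced in Sec.2. Sec.3 treats stationary solutions and a positivity property of the Gaussian average. The Szegő-type inequality is proved in Sec.4 and applied to entire solutions in Sec.5. Thms.1.1 and 1.3 are proved in Sec.6, and Thm.1.2 in Sec.7.

## 2 Continuous model

The continuous model is

$$\frac{\partial\rho_t}{\partial t}+\frac{\partial}{\partial\theta}\Big(\big(\omega+K\,\mathrm{Im}(\eta(t)e^{-i\theta})\big)\rho_t\Big)=0,\qquad \eta(t)=\iint e^{i\theta}\rho_t(d\theta,\omega)g(\omega)d\omega,\qquad\rho_0=h.\tag{2.1}$$

Let $M(S^1)$ be the Banach space of measures with the total variation norm. We denote by $\mathcal H$ the set of strongly measurable maps $\omega\mapsto h(\cdot,\omega)\in M(S^1)$ whose values are probability measures. Its metric is $\int\|h-h'\|g\,d\omega$.

We call $h$ *regular* if it extends to an entire function of $\omega$ which is bounded on every horizontal strip. An $\omega$-independent $h$ is regular. Convolution in $\omega$ with a narrow Gaussian shows that regular elements are dense in $\mathcal H$.

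Eq.(2.1) has a unique weak solution. It is obtained by transporting $h$ along the characteristic curves, and it depends continuously on $h$ on bounded time intervals [4, 6]. Put $u=K\eta/2$ and $\lambda=-i\omega$. Along a characteristic curve, $w=e^{i\theta}$ solves the Riccati equation

$$\dot w=-\lambda w+u-\bar uw^2.\tag{2.2}$$

It follows that $u,\dot u,\ddot u$ are bounded by constants depending only on $K$. We extend $u$ to $t<0$ by the value $u(0)$.

### 2.1 Complex frequencies

Fix $a\ge K^2+2K+5$. For $F$ holomorphic and polynomially bounded on $\mathrm{Re}\,\lambda\ge a$, put

$$\langle F\rangle=\frac1{2\pi i}\int_{\mathrm{Re}\lambda=a}F\,d\lambda,\qquad \ell(F)=\sqrt{2\pi}\,\langle Fe^{\lambda^2/2}\rangle,$$

the first whenever it converges. The line defining $\ell$ may be moved to the right. If it can be moved to the imaginary axis, then $\ell(F)=\int F(-i\omega)g(\omega)d\omega$. For instance,

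$$\ell(e^{-\lambda T})=\gamma(T):=e^{-T^2/2}.$$

Let $\mathcal O$ be the class of functions holomorphic and $O(|\lambda|^{-2})$ on $\mathrm{Re}\,\lambda\ge a$. Then $\langle F\rangle=0$ for $F\in\mathcal O$.

Let $\mathcal U$ be the set of Lipschitz functions $u:\mathbf R\to\mathbf C$ with $|u|\le K/2$. The closed unit disc is forward invariant under (2.2) when $\mathrm{Re}\,\lambda\ge0$. The difference of two solutions $w,w'$ evolves by the factor $\exp(-\int(\lambda+\bar u(w+w')))$. For $\mathrm{Re}\,\lambda\ge a$, it therefore decays at least like $e^{-t}$.

Hence, for such $\lambda$, there is a unique solution $z=z[u](t,\lambda)$ with $|z|\le1$ for all $t\in\mathbf R$, and it is holomorphic in $\lambda$. Subtracting two equations, and differentiating one, we obtain

$$z[u](t)-z[v](t)=\int_{-\infty}^te^{-\int_s^t(\lambda+\bar u(z[u]+z[v]))}\big((u-v)-(\bar u-\bar v)z[v]^2\big)\,ds,\tag{2.3}$$

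$$\dot z(t)=\int_{-\infty}^te^{-\int_s^t(\lambda+2\bar uz)}\big(\dot u-\dot{\bar u}z^2\big)\,ds.\tag{2.4}$$

In the same way, the equation

$$\dot x=|u|^2-\lambda x-x^2\tag{2.5}$$

has a unique solution $x=x[u](t,\lambda)$ with $|x|\le1$ for all $t$, which obeys analogous formulae. Since $\dot z$ and $\dot x$ are bounded, the equations give

$$z,\ x=O(|\lambda|^{-1})\qquad(\mathrm{Re}\,\lambda\ge a).\tag{2.6}$$

### 2.2 Entire solutions

Suppose that $h$ is regular. The solution $w$ of (2.2) with $w(0)=e^{i\theta}$ is holomorphic for $\mathrm{Re}\,\lambda>0$. Thus the integral over $\omega$ in (2.1) can be moved to $\mathrm{Re}\,\lambda=a$. On this line, $|w-z[u]|\le2e^{-t}$ and $h(S^1,i\lambda)=1$. Therefore, for $j\ge1$ and $\sigma\in\mathbf R$,

$$\iint e^{ij\theta+i\sigma\omega}\rho_t(d\theta,\omega)g\,d\omega=\ell\big(z[u](t)^je^{-\lambda\sigma}\big)+O(e^{-t}).\tag{2.7}$$

By (2.2), the time derivative of the error is also $O(e^{-t})$. Both bounds use only $|u|\le K/2$, and not the relation between $u$ and $h$.

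We call $u\in\mathcal U$ an *entire solution* if

$$u(t)=\frac K2\,\ell\big(z[u](t)\big)\qquad\text{for all }t\in\mathbf R.\tag{2.8}$$

Let $\mathcal E$ be the set of entire solutions. By (2.2) and (2.8), their first two derivatives are uniformly bounded. Hence $\mathcal E$ is compact in $C^1_{loc}$. It is invariant under translations in $t$ and under rotations $u\mapsto e^{i\psi}u$.

**Proposition 2.1.** Let $h_n\to h$ in $\mathcal H$, let $u_n$ be the corresponding mean fields, and let $t_n\to\infty$. A subsequence of $u_n(t_n+\cdot)$ converges in $C^1_{loc}$ to some $u\in\mathcal E$. Along it, the left side of (2.7) for $h_n$ at time $t_n$ tends to $\ell(z[u](0)^je^{-\lambda\sigma})$.

**Proof.** Compactness follows from the bound on $\ddot u_n$. Take a regular $h'$ at distance less than $\varepsilon$ from $h$, and transport $h'$ by the field $u_n$. For large $n$, the moments of the result differ from those of the solution for $h_n$ by less than $\varepsilon$, at all times. Apply (2.7) to $h'$. Then let $n\to\infty$, using (2.3), and finally let $\varepsilon\to0$. The case $j=1$, $\sigma=0$ at the times $t_n+t$ gives (2.8). ∎

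## 3 Stationary solutions and a positivity property

For $c>0$ and $\mathrm{Re}\,\lambda>0$, put

$$\kappa=\sqrt{\lambda^2+4c^2}\quad(\mathrm{Re}\,\kappa>0),\qquad \zeta=\frac{2c}{\kappa+\lambda}.$$

Then $z[c]=\zeta$, $x[c]=c\zeta=(\kappa-\lambda)/2$, and

$$\kappa=c(\zeta^{-1}+\zeta),\qquad\lambda=c(\zeta^{-1}-\zeta).$$

On the imaginary axis, there are two cases:

$$|\lambda|\le2c:\ \ \kappa\in[0,2c],\ |\zeta|=1;\qquad\quad|\lambda|>2c:\ \ \kappa\in i\mathbf R,\ -1<\zeta^2<0.\tag{3.1}$$

For the constant $u=c=Kr/2$, Eq.(2.8) reduces to (1.2). Hence the nonzero constants in $\mathcal E$ form the circle

$$S=\{u\equiv c_*e^{i\psi}\},\qquad c_*=Kr_*/2,$$

which is empty if $K\le K_c$. For $c=c_*$, the numbers $\zeta(-i\omega)^j$ are the Fourier coefficients of $\rho_*(\cdot,\omega)$.

We say that $\Phi(\lambda)$ is *positive* if $\Phi=\int_{[0,\infty)}e^{-b\lambda^2}m(db)$ for all large real $\lambda$, with a measure $m\ge0$. Sums, products and convergent series of positive functions are positive. Products correspond to convolutions of the measures. For a polynomially bounded holomorphic $\Phi$, put

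$$\check\Phi(b)=2\langle\lambda\Phi e^{b\lambda^2}\rangle,\qquad b>0.$$

**Lemma 3.1.** If $\Phi$ is holomorphic and $O(|\lambda|^{-1})$ on $\mathrm{Re}\,\lambda\ge a$, then $\Phi(\mu)=\int_0^\infty e^{-b\mu^2}\check\Phi(b)db$ for $\mu>a$. Moreover $\ell(\lambda\Phi)=\sqrt{\pi/2}\,\check\Phi(1/2)$. In particular, $\ell(\lambda\Phi)\ge0$ if $\Phi$ is positive.

**Proof.** By Fubini's theorem, the integral equals $\langle2\lambda\Phi/(\mu^2-\lambda^2)\rangle=\Phi(\mu)$. The rest follows from the definitions, the uniqueness of the Laplace transform and the continuity of $\check\Phi$. ∎

The functions $1/\lambda$, $e^{-\kappa T}$ $(T>0)$ and $\kappa-\lambda$ are positive, with the strictly positive densities

$$(\pi b)^{-1/2},\qquad T(4\pi b^3)^{-1/2}e^{-T^2/4b-4c^2b},\qquad(4\pi b^3)^{-1/2}(1-e^{-4c^2b}).$$

The case $c=0$ of the second formula shows that $e^{-\lambda T}$ is positive. The functions $\zeta$ and $(1-\zeta^2)/\lambda=2/(\kappa+\lambda)$ are positive multiples of $\kappa-\lambda$. Consequently, the kernels $k_\pm(\tau)=\ell((1\pm\zeta^2)e^{-\kappa\tau})$ satisfy

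$$0<k_-<k_+,\qquad\int_0^\infty k_+\,d\tau=\frac{\ell(\zeta)}{c}.\tag{3.2}$$

The last quantity equals $2/K$ when $c=c_*$.

Since $\lambda\,d\lambda=\kappa\,d\kappa$, we also have the rule

$$\langle\lambda\Phi(\kappa)e^{b\lambda^2}\rangle=e^{-4c^2b}\langle\lambda\Phi(\lambda)e^{b\lambda^2}\rangle.\tag{3.3}$$

**Lemma 3.2.** Let $c^2=21/20$ and $\Phi=\lambda/(\kappa+\lambda)^2$. Then $\check\Phi(b)>0$ for $0<b\le1/2$.

**Proof.** We have $16c^4\Phi=2\lambda^3+4c^2\lambda-2\kappa^3+8c^2\kappa$. The transforms of $\lambda$ and $\lambda^3$ are the first and second derivatives of $(\pi b)^{-1/2}$. Thus (3.3) yields

$$\check\Phi(b)=\frac{3-s-(3+2s)e^{-s}}{2s^2\sqrt{\pi b}},\qquad s=4c^2b\in(0,2.1].$$

The function $(3-s)e^s-3-2s$ vanishes at $s=0$ together with its derivative. It is strictly convex on $[0,1]$ and concave afterwards. At $s=2.1$ it equals $0.9(e^{2.1}-8)$, which is positive because $3\log2<2.1$. Hence it is positive on $(0,2.1]$. ∎

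## 4 A Szegő-type inequality

Fix $t\in\mathbf R$ and $u,v\in\mathcal U$. Put $q(\tau)=|v(t-\tau)|^2$ for $\tau\ge0$, and $x=x[v]$. The Schrödinger equation

$$\psi''=(\lambda^2/4+q)\psi$$

has the following two solutions. The first, $\varphi_\tau(\lambda)$, is determined by $\varphi_0=1$ and $\varphi_0'=\lambda/2$. The second is

$$\chi_\tau(\lambda)=\frac1{\lambda+x(t)}\exp\Big(-\int_0^\tau\Big(\frac\lambda2+x(t-s)\Big)ds\Big).$$

Their Wronskian is $\varphi'\chi-\varphi\chi'=1$. We put

$$y=\frac{x(t)}{\lambda+x(t)}\in\mathcal O.$$

The function $m=\varphi_\tau e^{-\lambda\tau/2}$ solves $m(\tau)=1+\lambda^{-1}\int_0^\tau(1-e^{-\lambda(\tau-s)})qm\,ds$. Since $q$ is Lipschitz, iteration gives, for fixed $T$ and $\mathrm{Re}\,\lambda\ge-a$,

$$\varphi_Te^{-\lambda T/2}=1+\frac1\lambda\int_0^Tq+O(|\lambda|^{-2}),\qquad\frac{\varphi_T'}{\varphi_T}=\frac\lambda2+O(|\lambda|^{-1}).\tag{4.1}$$

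Next, let $z_T(\lambda)$ be the value at time $t$ of the solution of (2.2) which vanishes at time $t-T$. It is holomorphic on $\mathrm{Re}\,\lambda\ge0$. As in (2.6), this solution is $O(|\lambda|^{-1})$ on the interval $[t-T,t]$. Duhamel's formula and an integration by parts give

$$z_T=\frac{u(t)-e^{-\lambda T}u(t-T)}{\lambda}+o(|\lambda|^{-1})\qquad(\lambda\to\pm i\infty).\tag{4.2}$$

Furthermore,

$$z[u](t)-z_T=O\big(e^{-T\,\mathrm{Re}\lambda}|\lambda|^{-1}\big)\qquad(\mathrm{Re}\,\lambda\ge a).\tag{4.3}$$

We write $\int_{i\mathbf R}F$ for $(2\pi)^{-1}\int F(-i\omega)\,d\omega$.

**Lemma 4.1.** For every $T>0$,

$$\int_{i\mathbf R}\big(|\varphi_T|^2-1-|\varphi_Tz_T|^2\big)\ \ge\ \int_0^T\big(q(\tau)-|u(t-\tau)|^2\big)d\tau,\tag{4.4}$$

$$\langle\varphi_T^2y\rangle=\int_{i\mathbf R}\big(|\varphi_T|^2-1\big).\tag{4.5}$$

**Proof.** Suppose that $F$ is holomorphic on $\mathrm{Re}\,\lambda\ge0$ and $F=C/\lambda+O(|\lambda|^{-2})$ with $C$ real. Cauchy's theorem for $F-C/(\lambda+1)$ gives $\int_{i\mathbf R}2\,\mathrm{Re}\,F=C$. We apply this twice.

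First, the identity

$$\mathrm{Re}(\bar\lambda\varphi_T'\overline{\varphi_T})=\frac{|\lambda|^2}{2}+\mathrm{Re}\,\lambda\int_0^T\Big(|\varphi'|^2+\Big(\frac{|\lambda|^2}4+q\Big)|\varphi|^2\Big)$$

shows that $\varphi_T\ne0$ for $\mathrm{Re}\,\lambda\ge0$, $\lambda\ne0$. Also $\varphi_T(0)\ge1$. Taking $F=\log(\varphi_Te^{-\lambda T/2})$ and using (4.1), we obtain

$$\int_{i\mathbf R}\log|\varphi_T|^2=\int_0^Tq .$$

Second, let $w$ be the solution defining $z_T$, and take $F=\int_{t-T}^t\bar uw\,ds$. By (2.2) and an integration by parts,

$$F=\frac1\lambda\int_{t-T}^t\big(|u|^2-\bar u\dot w-\bar u^2w^2\big)ds=\frac1\lambda\int_{t-T}^t|u|^2ds+O(|\lambda|^{-2}).$$

For imaginary $\lambda$, we have $\frac d{ds}\log(1-|w|^2)=-2\,\mathrm{Re}(\bar uw)$. Hence

$$\int_{i\mathbf R}\log(1-|z_T|^2)=-\int_{t-T}^t|u|^2ds.$$

Now (4.4) follows from $X-1\ge\log X$ with $X=|\varphi_T|^2(1-|z_T|^2)$.

To prove (4.5), compare initial values to obtain $\lambda\chi_T=\varphi_T(-\lambda)-y\varphi_T(\lambda)$. Thus

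$$\varphi_T^2y=\big(\varphi_T(\lambda)\varphi_T(-\lambda)-1\big)-(\lambda\varphi_T\chi_T-1).$$

The Wronskian relation, (2.6) and (4.1) give $(\varphi_T\chi_T)^{-1}=\lambda+O(|\lambda|^{-1})$. So the second term lies in $\mathcal O$. The first term is $O(|\lambda|^{-2})$ in the strip $|\mathrm{Re}\,\lambda|\le a$, and its integral can be moved to the imaginary axis. ∎

**Lemma 4.2.** For $F\in\mathcal O$ and $\mathrm{Re}\,\mu\ge a+5$,

$$F(\mu)=\int_0^\infty\mu\big(\mu+2x(t-T,\mu)\big)\chi_T(\mu)^2\,\langle\varphi_T^2F\rangle\,dT.\tag{4.6}$$

**Proof.** Write $\varphi=\varphi_\tau(\lambda)$ with $\mathrm{Re}\,\lambda=a$, $\chi=\chi_\tau(\mu)$, and $W=\varphi'\chi-\varphi\chi'$. The function $\varphi'/\varphi-\lambda/2$ solves an equation of the form (2.5) with initial value $0$, so its modulus is at most $1$. Hence $\varphi\chi$ and $W$ decay exponentially in $\tau$. Since $W'=(\lambda^2-\mu^2)\varphi\chi/4$, we have

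$$-\varphi^2(\chi^2)'=\Big(\frac{2W^2}{\lambda^2-\mu^2}-\frac{\varphi^2\chi^2}2\Big)'.$$

At $\tau=0$, we have $W=1+(\lambda-\mu)\chi_0/2$ and $\mu\chi_0=1-y(\mu)$. Integration yields

$$-\mu\int_0^\infty\varphi^2(\chi^2)'d\tau=\frac1{\mu-\lambda}+\frac{y(\mu)^2}{\mu+\lambda}.$$

Multiply by $F(\lambda)$ and apply $\langle\cdot\rangle$. Closing the contour to the right, we see that the right side gives $F(\mu)$. On the left side, $-(\chi^2)'=(\mu+2x(t-\tau,\mu))\chi^2$. ∎

## 5 Rigidity of entire solutions

For $u\in\mathcal E$ and $z=z[u]$, Eq.(2.8) gives

$$\frac d{dt}|u|^2=K\,\mathrm{Re}\,\ell(\bar u\dot z).\tag{5.1}$$

We estimate the right side from below in two ways.

### 5.1 Small mean field

For $u\in\mathcal U$, take $v=u$ in Sec.4 and define

$$D[u](t)=|u(t)|^2\,\ell(y)-\mathrm{Re}\,\ell\big(\bar u(t)^2z[u](t)^2\big).$$

Note that $\ell(y)$ is real.

**Proposition 5.1.** If $\sup|u|^2\le21/20$, then $D[u](t)\ge0$. If moreover $D[u](t)=0$ and $u(t)\ne0$, then $u$ is constant on $(-\infty,t]$.

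**Proof.** After a rotation, we may assume $u(t)>0$. Lemma 4.2 with $F=y-z^2$ gives

$$D[u](t)=u(t)^2\int_0^\infty\nu(T)\,\mathrm{Re}\langle\varphi_T^2(y-z^2)\rangle\,dT,\qquad\nu(T)=\ell\big(\lambda(\lambda+2x(t-T))\chi_T^2\big).$$

By (4.3), $\varphi_T^2(z^2-z_T^2)\in\mathcal O$. Thus $z$ may be replaced by $z_T$, and then the contour may be moved to the imaginary axis. Here $q(\tau)=|u(t-\tau)|^2$, so Lemma 4.1 yields

$$\mathrm{Re}\langle\varphi_T^2(y-z^2)\rangle=\int_{i\mathbf R}\big(|\varphi_T|^2-1-\mathrm{Re}(\varphi_Tz_T)^2\big)\ge2\int_{i\mathbf R}\big(\mathrm{Im}(\varphi_Tz_T)\big)^2.\tag{5.2}$$

Let us show that $\nu(T)>0$. Take $c^2=21/20$ and put $\xi=(\kappa-\lambda)/2-x$. Then

$$\dot\xi=(c^2-|u|^2)-\kappa\xi+\xi^2,\qquad\text{so}\qquad\xi(t)=\int_0^\infty e^{-\kappa\tau}\big(c^2-|u|^2+\xi^2\big)(t-\tau)\,d\tau .$$

For large real $\lambda$, Picard iteration starting from $0$ converges to $\xi$. All increments are positive in the sense of Sec.3, and so $\xi$ is positive.

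Since $\lambda+x=(\lambda+\kappa)/2-\xi$, the formula $x(t)=\int_{-\infty}^t|u(s)|^2e^{-\int_s^t(\lambda+x)}ds$ shows that $x$ is positive. Also

$$\chi_T=\frac{2e^{-\kappa T/2}}{\kappa+\lambda}\,E,\qquad E=e^{\int_{t-T}^t\xi}\sum_{n\ge0}\Big(\frac{2\xi(t)}{\kappa+\lambda}\Big)^n,$$

where $E-1$ is positive. Therefore

$$(\lambda+2x(t-T))\chi_T^2=\frac{4\lambda}{(\kappa+\lambda)^2}\cdot e^{-\kappa T}E^2+2x(t-T)\chi_T^2 .$$

The last term is positive. The transform of the first term on $0<b\le1/2$ is a convolution which involves the transform of $\lambda/(\kappa+\lambda)^2$ only on that interval. Lemmas 3.1 and 3.2 give $\nu(T)>0$.

This proves $D[u](t)\ge0$. If equality holds, then (5.2) shows that $\varphi_Tz_T$ is real on the imaginary axis for almost every $T$. By (4.1) and (4.2),

$$\varphi_Tz_T=\frac{2u(t)\sinh(\lambda T/2)}{\lambda}+\frac{(u(t)-u(t-T))e^{-\lambda T/2}}{\lambda}+o(|\lambda|^{-1}).$$

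The first term is real. Hence $u(t-T)=u(t)$. ∎

**Proposition 5.2.** If $v\in\mathcal U$ is $C^1$ with compact support, then

$$\int_{\mathbf R}\mathrm{Re}\,\ell\big(\bar v\dot z[v]\big)\,dt\ \ge\ \int_{\mathbf R}D[v]\,dt .$$

**Proof.** Write $z=z[v]$ and $x=x[v]$. Eq.(2.5) gives

$$|v|^2(1-y)=\lambda x+\lambda\frac d{dt}\log(1+x/\lambda).$$

Together with $\bar v\dot z=|v|^2-\bar v^2z^2-\lambda\bar vz$, this reduces the claim to

$$\mathrm{Re}\,\ell\Big(\lambda\int\bar vz\,dt\Big)\le\ell\Big(\lambda\int x\,dt\Big).\tag{5.3}$$

We interpret both sides as heat traces. Let $V(t)$ be a continuous Hermitian $2\times2$ matrix with compact support. Let $e_j(V)$ be the Dirichlet eigenvalues of $-d^2/dt^2+V$ on $[-L,L]$. Let $P_V$ solve $P''=(\lambda^2/4+V)P$ with $P(-L)=0$, $P'(-L)=I$. Hadamard factorization gives the standard determinant formula [11]

$$\Delta_V(\lambda):=\frac{\det P_V(L)}{\det P_0(L)}=\prod_j\frac{\lambda^2/4+e_j(V)}{\lambda^2/4+e_j(0)} .$$

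Take the line defining $\ell$ far to the right. Integrating by parts in $\lambda$ in each factor, we obtain

$$\ell(\lambda\log\Delta_V)=-\sqrt{2\pi}\sum_j\big(e^{-2e_j(V)}-e^{-2e_j(0)}\big).$$

The trace of the exponential is a convex function of a selfadjoint operator (Peierls' inequality [2]). So the left side is concave in $V$.

The matrix solution equal to $e^{\lambda t/2}I$ near $-\infty$ has the form $e^{\lambda t/2}A_V+e^{-\lambda t/2}B_V$ near $+\infty$, where $A_V=I+O(|\lambda|^{-1})$. As $L\to\infty$, $\Delta_V\to\det A_V$ uniformly on the line. Hence $\Lambda(V)=\ell(\lambda\log\det A_V)$ is concave in $V$.

Now put

$$U=\begin{pmatrix}0&\bar v\\ v&0\end{pmatrix},\qquad J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad V_\pm=|v|^2I\pm\dot U .$$

Since $V_-=JV_+J$, concavity gives $\Lambda(V_+)\le\Lambda(|v|^2I)$.

For the potential $|v|^2I$, the solution is $\exp(\lambda t/2+\int^tx)I$. Thus $\log\det A=2\int x\,dt$.

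Solutions of the Dirac systems $\psi'=(U\pm\lambda J/2)\psi$ solve $\psi''=(\lambda^2/4+V_+)\psi$. For the upper sign, one such solution is $\exp(\lambda t/2+\int^t\bar vz)\,(1,z)^{\mathsf T}$. For the lower sign, a solution is obtained from it by exchanging the components and applying $F(\lambda)\mapsto\overline{F(\bar\lambda)}$. Thus $A_{V_+}$ is diagonal, and $\Lambda(V_+)=2\,\mathrm{Re}\,\ell(\lambda\int\bar vz\,dt)$. This proves (5.3). ∎

**Corollary 5.3.** If $u\in\mathcal E$ and $\sup|u|^2\le21/20$, then for all $t_1<t_2$,

$$\int_{t_1}^{t_2}D[u]\,dt\le C\varepsilon,\qquad\varepsilon:=\sup_{t\notin[t_1,t_2]}|u(t)|,$$

where $C$ depends only on $K$.

**Proof.** Let $v=\vartheta u$, where $\vartheta$ is a smooth function with values in $[0,1]$, equal to $1$ on $[t_1,t_2]$ and to $0$ outside $[t_1-1,t_2+1]$. By (2.3), its analogue for $x$, and (2.2), replacing $u$ by $v$ changes $D$ and $\ell(\dot z)$ on $[t_1,t_2]$ by $O(\varepsilon e^{-(t-t_1)})$. On the two remaining unit intervals, $|v|\le\varepsilon$.

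By (5.1), the left side in Prop.5.2 therefore equals $(|u(t_2)|^2-|u(t_1)|^2)/K+O(\varepsilon)=O(\varepsilon)$. By Prop.5.1, $D[v]\ge0$ everywhere. So the right side is at least $\int_{t_1}^{t_2}D[u]\,dt-O(\varepsilon)$. ∎

### 5.2 Large mean field

Put $\gamma_0=\gamma$ and $\gamma_{n+1}(T)=\int_T^\infty\gamma_n$. Then $\gamma_n(T)=\ell(\lambda^{-n}e^{-\lambda T})$. With the Catalan numbers $C_n=1,2,5,\dots$ for $n=1,2,3,\dots$, define

$$\alpha(T)=\sum_{n\ge1}C_nc^{2n}\gamma_{2n-2}(T).$$

Note that $\gamma''=(T^2-1)\gamma$ changes sign at $T=1$. Put

$$M=\Big(\int_0^1T\,\gamma''(T)^2dT\Big)^{1/2}=\Big(\frac12-\frac1e\Big)^{1/2}=0.3634\ldots$$

**Lemma 5.4.** If $c^2\ge21/20$, then $\int_1^\infty\min(\alpha,\gamma'')\,dT>M$.

**Proof.** We have $\alpha\ge\alpha_0:=1.05\gamma+2.2\gamma_2+5.7\gamma_4$. The ratio $\alpha_0/\gamma$ is decreasing, because

$$\frac{\gamma_n(T)}{\gamma(T)}=\int_0^\infty\frac{s^{n-1}}{(n-1)!}e^{-Ts-s^2/2}ds\qquad(n\ge1).$$

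The same formula gives $n\gamma_{n+1}=\gamma_{n-1}-T\gamma_n$. At $T=1.6$, the values $\gamma=0.278037$ and $\gamma_1=0.137361$ yield

$$\gamma_2=0.05826,\quad\gamma_3=0.02207,\quad\gamma_4=0.00765,\quad\gamma_5=0.00246 .$$

Thus $0<\alpha_0-\gamma''<0.031$ and $\alpha_0/\gamma<1.68$ at $T=1.6$. It follows that $\alpha_0$ and $\gamma''$ cross exactly once on $[1,\infty)$, at a point of $(1.6,1.64)$. Between $1.6$ and that point, $\alpha_0-\gamma''<0.031$. Hence the integral is at least

$$\int_1^{1.6}\gamma''+\int_{1.6}^\infty\alpha_0-0.04\cdot0.031\ >\ 0.1616+0.2067-0.0013=0.367 .\qquad∎$$

We shall use Nehari's theorem [16, 18] in the following form. Let $k$ be a bounded function with compact support in $[0,\infty)$. Then there is a bounded holomorphic function $n(\kappa)$ on $\mathrm{Re}\,\kappa>0$ such that, almost everywhere on the imaginary axis, $|\int k(T)e^{\kappa T}dT-n(\kappa)|$ is at most the norm of the Hankel operator with kernel $k(s+s')$ on $L^2(0,\infty)$. This norm is at most the Hilbert–Schmidt norm $(\int T|k|^2dT)^{1/2}$.

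**Proposition 5.5.** Let $u\in\mathcal U$. Suppose that $c=|u(t)|$ satisfies $c^2\ge21/20$, and that $|u(s)|\le c$ for $s\le t$. Then $\mathrm{Re}\,\ell(\bar u\dot z)(t)\ge0$. Equality holds only if $u(s)=u(t)$ for all $s\le t-1$.

**Proof.** We may assume $u(t)=c$. Take $v\equiv c$ in Sec.4. Then

$$\varphi_T=\cosh\frac{\kappa T}2+\frac\lambda\kappa\sinh\frac{\kappa T}2=\frac{e^{\kappa T/2}+\zeta^2e^{-\kappa T/2}}{1+\zeta^2}.\tag{5.4}$$

Put $\beta_T=(2c/\kappa)\sinh(\kappa T/2)$. On the imaginary axis, $\beta_T$ is real and $|\varphi_T|^2=1+\beta_T^2$. The analogue of $z_T$ for the constant field $c$ is $\beta_T/\varphi_T$. Put

$$f=\zeta-z[u](t),\qquad f_T=\beta_T/\varphi_T-z_T .$$

For $\Theta$ bounded and holomorphic on $\mathrm{Re}\,\lambda>0$, define

$$L_T=\mathrm{Re}\langle2\varphi_T^2\zeta f\rangle,\qquad Q_T(\Theta)=\mathrm{Re}\langle\varphi_T^2\Theta f^2\rangle .$$

*Step 1: the basic inequality.* By (4.3), applied to $u$ and to $c$,

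$$L_T=\int_{i\mathbf R}2\beta_T\,\mathrm{Re}(\varphi_Tf_T),\qquad Q_T(\Theta)=\int_{i\mathbf R}\mathrm{Re}\big(\Theta\,(\varphi_Tf_T)^2\big).$$

The integrand on the left of (4.4) is

$$\beta_T^2-|\beta_T-\varphi_Tf_T|^2=2\beta_T\,\mathrm{Re}(\varphi_Tf_T)-|\varphi_Tf_T|^2,$$

and the right side of (4.4) is nonnegative. Hence, for every number $\nu\ge0$,

$$\nu L_T-Q_T(\Theta)\ge\int_{i\mathbf R}(\nu-|\Theta|)\,|\varphi_Tf_T|^2.\tag{5.5}$$

*Step 2: expansion of $\dot z$.* At time $t$, Eq.(2.2) gives

$$\dot z=\kappa f-cf^2=\frac c2\Big[(2\zeta f-f^2)+\zeta^{-2}(2\zeta f-\zeta^2f^2)\Big].$$

Both expressions in parentheses lie in $\mathcal O$, so Lemma 4.2 applies to them. In the present case, the weight in (4.6) is $c^{-2}\lambda\kappa\zeta^2e^{-\kappa T}$, evaluated at $\mu$. Since $\zeta=(c/\kappa)(1+\zeta^2)$, we have $\zeta^2=\sum_{n\ge1}C_n(c/\kappa)^{2n}$. Rule (3.3) then gives

$$\ell(\lambda\kappa\zeta^2e^{-\kappa T})=e^{-2c^2}\alpha(T),\qquad\ell(\lambda\kappa e^{-\kappa T})=e^{-2c^2}\gamma''(T).$$

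Therefore

$$I:=2ce^{2c^2}\,\mathrm{Re}\,\ell(\dot z)=\int_0^\infty\Big[(\alpha+\gamma'')L_T-Q_T(\alpha+\gamma''\zeta^2)\Big]dT.\tag{5.6}$$

Here $\alpha+\gamma''\ge(c^2-1+T^2)\gamma>0$. By (5.5), the integrand is nonnegative for $T\ge1$. For $T<1$, it equals

$$(\alpha+\gamma'')\big(L_T-Q_T(1)\big)-|\gamma''|\,Q_T(1-\zeta^2),\tag{5.7}$$

and only the first term is known to be nonnegative.

*Step 3: transfer of the remaining term to $T>1$.* By (5.4), $\varphi_T^2-e^{\kappa T}(1+\zeta^2)^{-2}$ is bounded on $\mathrm{Re}\,\lambda\ge a$. Hence

$$Q_T(\Theta)=\mathrm{Re}\big\langle e^{\kappa T}(1+\zeta^2)^{-2}\Theta f^2\big\rangle.\tag{5.8}$$

By Nehari's theorem, there is a bounded holomorphic $n$ such that

$$p(\kappa)=\int_0^1|\gamma''(s)|e^{\kappa s}ds-n(\kappa)$$

satisfies $|p|\le M$ on the imaginary axis. Averaging $n(\kappa)$ with $\overline{n(\bar\kappa)}$, we may assume that $p$ is real for real $\kappa$. For $T\ge1$, the function $\Sigma_T=e^{-\kappa T}p(\kappa)/M$ is bounded on $\mathrm{Re}\,\kappa>0$. So $|\Sigma_T|\le1$ there, by the maximum principle.

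The term involving $n$ belongs to $\mathcal O$ when inserted in (5.8). Thus, for every $T\ge1$,

$$\int_0^1|\gamma''(s)|\,Q_s(1-\zeta^2)\,ds=M\,Q_T\big((1-\zeta^2)\Sigma_T\big).\tag{5.9}$$

By Lemma 5.4, there is $\theta_0\in(0,1)$ such that $m=\theta_0\min(\alpha,\gamma'')$ satisfies $\int_1^\infty m\,dT=M$. Average (5.9) with the weight $m/M$. From (5.6) and (5.7), we obtain

$$I\ge\int_1^\infty\big[(\alpha+\gamma'')L_T-Q_T(\Theta_T)\big]dT,$$

where

$$\Theta_T=(\alpha-m)+(\gamma''-m)\zeta^2+m\big[(1+\zeta^2)+(1-\zeta^2)\Sigma_T\big].$$

The last bracket has modulus at most $2$ on the imaginary $\lambda$-axis, by (3.1). Indeed, if $|\lambda|<2c$, then $\Sigma_T\in[-1,1]$, and the bracket is a convex combination of $2$ and $2\zeta^2$. If $|\lambda|>2c$, then $1+\zeta^2$ and $1-\zeta^2$ are positive numbers with sum $2$. Therefore (5.5) gives

$$I\ge\int_1^\infty(\gamma''-m)\int_{i\mathbf R}(1-|\zeta|^2)\,|\varphi_Tf_T|^2\,dT\ge0 .$$

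If $I=0$, then for almost every $T>1$, $f_T$ vanishes at all imaginary $\lambda$ with $|\lambda|>2c$. By (4.2), $u(t-T)=c$. ∎

### 5.3 Invariant sets

**Theorem 5.6.** Let $\Omega\subset\mathcal E$ be nonempty, compact and invariant under translations. If $\Omega\cap S=\emptyset$, then $\Omega=\{0\}$.

**Proof.** No element of $\Omega$ is a nonzero constant on a half line $(-\infty,t]$. Otherwise its translates would converge to an element of $S$. Let $c=\max_{u\in\Omega}|u(0)|$.

Suppose that $c^2\ge21/20$, and let $u$ attain the maximum. Then the left side of (5.1) vanishes at $t=0$. By Prop.5.5, $u$ is a nonzero constant on $(-\infty,-1]$, which is impossible.

Hence $c^2<21/20$. By Prop.5.1, the continuous function $u\mapsto D[u](0)$ on $\Omega$ is nonnegative, and it vanishes only where $u(0)=0$. Fix $u\in\Omega$. By Cor.5.3, $D[u]$ is integrable on $\mathbf R$. It is uniformly continuous because $\Omega$ is compact, so it tends to $0$ as $t\to\pm\infty$. By compactness again, $u(t)\to0$ as $t\to\pm\infty$.

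Now let $t_1\to-\infty$ and $t_2\to\infty$ in Cor.5.3. We obtain $D[u]\equiv0$, and so $u\equiv0$. ∎

## 6 Global stability

If $K\le K_c$, then Thm.5.6 with $\Omega=\mathcal E$ gives $\mathcal E=\{0\}$. Together with Prop.2.1, this proves Thms.1.1 and 1.3 in that case. From now on, $K>K_c$.

We need to know that $S$ traps nearby orbits. Local stability is known in other topologies [9, 7]. We give a short proof of the form required here.

**Lemma 6.1.** There is no sequence $u_n\in\mathcal U$, with $u_n$ of class $C^1$ on $[-n,0]$ and $\varepsilon_n:=|\dot u_n(0)|>0$, that has the following properties.

(a) $u_n(0)>0$, and $u_n\to c_*$ locally uniformly on $(-\infty,0]$.

(b) $|\dot u_n(t)|\le(1+1/n)e^{|t|/n}\varepsilon_n$ for $t\le0$.

(c) $u_n-\frac K2\ell(z[u_n])=o(\varepsilon_n)$ in $C^1$ on compact subsets of $(-\infty,0]$.

**Proof.** Suppose that such a sequence exists. By (2.4) and (b), the functions $\ell(\dot z[u_n])/\varepsilon_n$ are locally bounded and locally Lipschitz, uniformly in $n\ge2$. By (c), a subsequence of $\dot u_n/\varepsilon_n$ converges locally uniformly to some $v$ with $|v|\le1=|v(0)|$. Passing to the limit in (2.4), with $c=c_*$, we obtain for $t\le0$

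$$\mathrm{Re}\,v(t)=\frac K2\int_0^\infty k_-(\tau)\,\mathrm{Re}\,v(t-\tau)\,d\tau,\qquad\mathrm{Im}\,v(t)=\frac K2\int_0^\infty k_+(\tau)\,\mathrm{Im}\,v(t-\tau)\,d\tau .$$

By (3.2), the first kernel has mass less than one, so $\mathrm{Re}\,v=0$. The second kernel is strictly positive with mass one, and $|\mathrm{Im}\,v|$ attains its maximum at $0$. Hence $v\equiv\pm i$.

Now apply (2.3) to $u_n$ and the real constant $c_n=u_n(0)$. Since $\ell(z[c_n])$ is real, (c) gives

$$\mathrm{Im}\,\ell\big(z[u_n](0)-z[c_n]\big)=o(\varepsilon_n).$$

We have $(u_n(-\tau)-c_n)/\varepsilon_n\to\mp i\tau$. Dividing by $\varepsilon_n$ and passing to the limit, we obtain $\int_0^\infty\tau k_+\,d\tau=0$. This contradicts (3.2). ∎

Put $\delta(u,t)=|\dot u(t)|+\big||u(t)|-c_*\big|$.

**Lemma 6.2.** Suppose either that $u_n\in\mathcal E$, or that $u_n$ are the mean fields of a convergent sequence in $\mathcal H$ and $s_n\to\infty$. If $u_n(s_n+\cdot)$ converges in $C^1_{loc}$ to an element of $S$, then $\sup_{t\ge s_n}\delta(u_n,t)\to0$.

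**Proof.** Suppose not. For each small $\delta_0>0$ and infinitely many $n$, there is a first time $t_n>s_n$ with $\delta(u_n,t_n)=\delta_0$. Moreover $t_n-s_n\to\infty$. A limit $u\in\mathcal E$ of $u_n(t_n+\cdot)$ satisfies $\delta(u,t)\le\delta_0=\delta(u,0)$ for $t\le0$. It is not constant on $(-\infty,0]$, since such a constant would have modulus $0$ or $c_*$.

Translate $u$ to a time at which $|\dot u|$ is nearly maximal on $(-\infty,0]$, and rotate it so that $u(0)>0$. Letting $\delta_0\to0$, we obtain a sequence excluded by Lemma 6.1. ∎

**Proof of Theorem 1.3.** Let $u\in\mathcal E\setminus S$ be nonzero. If its translates accumulated on $S$ as $t\to-\infty$, Lemma 6.2 would give $\delta(u,\cdot)\equiv0$, that is, $u\in S$. Hence their set of limits is $\{0\}$, by Thm.5.6.

On the other hand, the closure of the set of all translates of $u$ meets $S$, again by Thm.5.6. Thus the translates accumulate on $S$ as $t\to+\infty$. Lemma 6.2 gives $\delta(u,t)\to0$. ∎

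**Proof of Theorem 1.1.** Let $\Omega$ be the set of limits of $u(t_n+\cdot)$ with $t_n\to\infty$. By Prop.2.1, it is a nonempty compact invariant subset of $\mathcal E$. By Thm.5.6, either $\Omega=\{0\}$ or $\Omega$ meets $S$. In the second case, Lemma 6.2 gives $\delta(u,t)\to0$, so $\Omega\subset S$. Prop.2.1 then identifies the limits of all Fourier coefficients of $\rho_tg$. This proves (i) or (ii).

Suppose that $h$ is regular and (ii) holds. Assume that $e^{t/n}|\dot u(t)|$ is unbounded for every $n$. Choose $t_n\ge n$ at which this function is at least $1$ and is maximal over $[0,t_n]$. After a rotation, $u(t_n+\cdot)$ satisfies (a) and (b) of Lemma 6.1. It satisfies (c) by (2.7), because $\varepsilon_n\ge e^{-t_n/n}$. This is impossible. Hence $\dot u$ decays exponentially, and $\eta$ converges at an exponential rate. ∎

## 7 The basin of the partially locked state

**Proposition 7.1.** The set of $h\in\mathcal H$ for which (ii) holds is open.

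**Proof.** Let $h_n\to h$, where $h$ satisfies (ii). If $s_n\to\infty$ slowly enough, then $u_n(s_n+\cdot)-u(s_n+\cdot)\to0$ in $C^1_{loc}$, by continuous dependence. By Lemma 6.2, $u_n$ does not tend to zero when $n$ is large. Thm.1.1 then gives (ii) for $h_n$. ∎

Let $h^0(\theta)$ be the Poisson kernel with Fourier coefficients $2^{-|j|}$.

**Lemma 7.2.** Alternative (ii) holds for $h^0$.

**Proof.** By symmetry, $u$ is real. The flow of (2.2) is holomorphic in the initial point. So its average over $h^0$ is the solution $z$ with $z(0)=1/2$. Duhamel's formula gives

$$u(t)=\frac K4\gamma(t)+\frac K2\int_0^tk(t,s)u(s)\,ds,\qquad k(t,s)=\ell\big((1-z(s)^2)e^{-\lambda(t-s)}\big).$$

The function $\Phi=(1-z(s)^2)/\lambda$ is positive, because

$$\check\Phi(b)=\frac1\pi\int\mathrm{Re}\big(1-z(s,-i\omega)^2\big)e^{-b\omega^2}d\omega\ge0.$$

Hence $k\ge0$ by Lemma 3.1, and therefore $u>0$.

Suppose that $u\to0$. Then $k(t,t-\tau)\to\gamma(\tau)$ locally uniformly in $\tau$. Since $K>K_c$, there is $L$ with $\frac K2\int_0^L\gamma>1$. Thus $u(t)>\min_{[t-L,t]}u$ for all large $t$. This is impossible for a positive function tending to zero. ∎

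**Proposition 7.3.** If $h$ is regular, then (ii) holds for $h_s=(1-s)h+sh^0$ for all but finitely many $s\in[0,1]$.

**Proof.** Let $u_s$ be the mean field of $h_s$, and let $E$ be the set of $s$ with $u_s(t)\to0$. By Prop.7.1 and Lemma 7.2, $E$ is closed and $1\notin E$. Let $X=C_0([0,\infty),\mathbf C)$, regarded as a real Banach space.

We first show that $s\mapsto u_s$ is continuous from $E$ to $X$. Otherwise, there are $s_n\to s$ in $E$ and $t_n\to\infty$ with $|u_{s_n}(t_n)|$ bounded away from zero. By Prop.2.1, a subsequence of $u_{s_n}(t_n+\cdot)$ converges to a nonzero entire solution. That solution approaches $S$, by Thm.1.3. A diagonal argument and Lemma 6.2 then contradict $s_n\in E$.

For $v\in X$ with $\|v\|<K$, let $w[v](t,\theta,\lambda)$ solve (2.2) with field $v$ and initial value $e^{i\theta}$, where $\mathrm{Re}\,\lambda=a$. It tends to zero uniformly as $t\to\infty$. Its integral equation is polynomial in $(w,v,\bar v)$, and the linearization in $w$ is invertible because $\mathrm{Re}(\lambda+2\bar vw)\ge1$. By the implicit function theorem, $w[v]$ is real analytic in $v$ with respect to the supremum norm. Hence

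$$G(v,s)=v-\frac K2\,\ell\Big(\int w[v]\,h_s(d\theta,i\lambda)\Big)$$

is a real analytic map into $X$. For $s\in[0,1]$, we have $G(v,s)=0$ exactly when $s\in E$ and $v=u_s$.

The derivative $\partial_vG$ is the identity minus a Volterra operator, so it is injective. As in (2.3), the two kernels of this Volterra operator act on the increment and on its conjugate. They are $O(e^{-(t-t')})$ and Lipschitz in $t$. As $t\to\infty$, they approach $\frac K2\gamma(t-t')$ and $0$, respectively, in $L^1(dt')$. Thus $\partial_vG$ is a compact perturbation of the Wiener–Hopf operator with symbol

$$1-\frac K2\int_0^\infty\gamma(\tau)e^{i\omega\tau}d\tau .$$

The imaginary part of this symbol vanishes only at $\omega=0$, where the symbol equals $1-K/K_c\ne0$. A Wiener–Hopf operator with an integrable kernel and a nonvanishing symbol is Fredholm on $X$ (Krein [12]). So $\partial_vG$ is an injective Fredholm operator.

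By the Lyapunov–Schmidt reduction and the continuity proved above, $E$ coincides near each of its points with the common zeros of finitely many analytic functions of $s$. Hence every point of $E$ is either isolated or interior in $[0,1]$. The accumulation points of $E$ therefore form an open and closed subset of $[0,1]$ which does not contain $1$. This subset is empty, so $E$ is finite. ∎

**Proof of Theorem 1.2.** Openness is Prop.7.1. Regular initial conditions are dense, so Prop.7.3 with $s\to0$ gives density. Convolution in $\omega$ and mixing with $h^0$ both preserve the class of densities and the class of $\omega$-independent measures. Hence the conclusion also holds within each of these classes. ∎
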